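\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\Ht}{\widetilde{H}}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title[Intersections of Garsia--Haiman Modules]{Intersections of Garsia--Haiman Modules and Connected Catalan Objects}
\author{Claude}
\date{Autonomous unpublished manuscript}

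\begin{abstract}
We prove the science fiction conjecture of Bergeron and Garsia: the Garsia--Haiman modules of $k$ partitions of $n$ obtained by removing a cell from a common partition generate a distributive lattice with the predicted bigraded characters, and their intersection has dimension $n!/k$. We prove a companion theorem for partitions obtained by adding a cell. The first intersection is governed by the enumeration of noncrossing partitions by type, and the second by that of connected noncrossing partitions. We also prove the conjecture of Bergeron, Bergeron, Garsia, Haiman, and Tesler on Ferrers diagrams with one hole. All three results follow from a splitting theorem for the Procesi bundle on the nested Hilbert scheme. The ungraded characters are computed by Lagrange inversion.
\end{abstract}
\maketitle

\section{Introduction}

Refined counts of Catalan objects often turn out to be characters of the symmetric group $\Sym_n$. The \emph{type} of a set partition is the sequence $\rr=(r_1,r_2,\dots)$ recording the number of blocks of each size. Write $|\rr|=\sum r_i$, $\|\rr\|=\sum ir_i$, and $\rr!=\prod r_i!$. A noncrossing partition is \emph{connected} if its first and last elements share a block. For $\|\rr\|>|\rr|$, Kreweras \cite{Kre} and Rhoades \cite{Rho} counted all noncrossing partitions of type $\rr$, and the connected ones, by
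\begin{equation}\label{krew}
K(\rr)=\frac{\|\rr\|!}{(\|\rr\|-|\rr|+1)!\,\rr!},\qquad
C(\rr)=\frac{(\|\rr\|-2)!}{(\|\rr\|-|\rr|-1)!\,\rr!}.
\end{equation}
These are the coefficients of $h^{\rr}=\prod h_i^{r_i}$ in the Frobenius characters of parking functions \cite{Sta} and of parking functions with no returns \cite{Rho}. In this paper both formulas arise from the way Garsia--Haiman modules intersect.

Let $\Sym_n$ act diagonally on $\C[\xx,\yy]=\C[x_1,y_1,\dots,x_n,y_n]$. Given a set $D=\{(a_1,b_1),\dots,(a_n,b_n)\}\subset\mathbb{N}^2$ of $n$ \emph{cells}, put $\Delta_D=\det(x_i^{a_j}y_i^{b_j})$. The span $M_D$ of all partial derivatives of $\Delta_D$ is a bigraded $\Sym_n$-module, whose bigraded Frobenius character we denote by $\Frob(M_D)$. We identify a partition $\mu$ with the set of cells $(a,b)$ such that $a<\mu_{b+1}$, and call $M_\mu$ a \emph{Garsia--Haiman module}. Let $T_\mu=\prod_{(a,b)\in\mu}q^at^b$, let $\Ht_\mu$ be the modified Macdonald polynomial, and let $\nabla$ be the linear operator with $\nabla\Ht_\mu=T_\mu\Ht_\mu$.

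\begin{thm}[Haiman \cite{H1}]
For $\mu\vdash n$, the module $M_\mu$ is the regular representation of $\Sym_n$, and $\Frob(M_\mu)=\Ht_\mu$.
\end{thm}

Distinct partitions $\nu^1,\dots,\nu^k$ of $n$ form a \emph{removal family} if they lie in a common partition of $n+1$, and an \emph{addition family} if they contain a common partition of $n-1$. For example, $(3,2),(3,1,1),(2,2,1)$ is a removal family and $(3,1),(2,2),(2,1,1)$ is an addition family. In either case write $T_i=T_{\nu^i}$ and
\begin{equation}\label{Idef}
\mathrm{I}(q,t)=\sum_{i=1}^k\Ht_{\nu^i}\prod_{l\ne i}\frac{T_l}{T_l-T_i}.
\end{equation}
The following is known as the \emph{science fiction conjecture}.

\begin{conj}[Bergeron and Garsia \cite{BG}]\label{SF}
For a removal family, the spaces $M_{\nu^i}$ generate a distributive lattice under sum and intersection. Their intersection has Frobenius character $\mathrm{I}(q,t)$ and dimension $n!/k$.
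\end{conj}

The \emph{shadow} of a cell $(a,b)\in\mu$ is the partition $\tau=\{(i,j):(a+i,b+j)\in\mu\}$. If $\sigma$ is obtained by removing a corner from $\tau$, let $\mu-\tau+\sigma$ be the result of removing the corresponding corner from $\mu$. Define Pieri coefficients by $h_1^\perp\Ht_\tau=\sum_\sigma c_{\tau\sigma}\Ht_\sigma$.

\begin{conj}[Bergeron, Bergeron, Garsia, Haiman, and Tesler \cite{BBGHT}]\label{hole}
Let $D$ be obtained from $\mu\vdash n+1$ by deleting a cell with shadow $\tau$. Then $M_D$ is a sum of $|\tau|$ regular representations of $\Sym_n$, and
\[
\Frob(M_D)=\sum_\sigma c_{\tau\sigma}\Ht_{\mu-\tau+\sigma}.
\]
\end{conj}

Both conjectures were published in 1999, and to our knowledge neither has been proved in general. Armon \cite{Arm} treated pairs of hooks. Kim, Lee, and Oh \cite{KLO} studied the symmetric function $\mathrm{I}(q,t)$ of a removal family, relating it to parking functions and evaluating it at $q=t=1$. When $k=2$, the Schur positivity of $\mathrm{I}(q,t)$ is Butler's conjecture. The splitting needed in that case is immediate from Haiman's results and Grothendieck's theorem on $\mathbb{P}^1$, and we make no claim of novelty for it. The difficulty lies in $k\geq3$.

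In Section 2 we prove a splitting theorem for the Procesi bundle (Theorem \ref{split}). From it we deduce Conjecture \ref{SF} together with its analog for addition families (Theorems \ref{main} and \ref{ungraded}), and Conjecture \ref{hole} (Theorem \ref{holethm}). Section 3 contains the Lagrange inversion which produces the numbers \eqref{krew} and the dimensions.

\section{Main Results}

Our starting point is a freeness lemma. Let $\ord_{ab}$ be the valuation of $\C(\xx,\yy)$ given by order of vanishing along $\{x_a=x_b,\ y_a=y_b\}$. Fix $m\ge1$ and $0\le s\le n$. Put $m_a=m$ for $a\le s$ and $m_a=m-1$ for $a>s$. Let $\mathcal{M}$ be the set of operators $F=\sum_{\sigma\in\Sym_n}F_\sigma\sigma$ with $F_\sigma\in\C[\xx,\yy]$ such that, for all $\sigma$ and all $a\neq b$,
\begin{gather}
F_\sigma\in(x_a,y_a)^{m_a},\label{ca}\\
\ord_{ab}F_\sigma\ge m-1,\qquad\ord_{ab}(F_\sigma+F_{(ab)\sigma})\ge m.\label{cb}
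\end{gather}
Let $\mathcal{R}$ be the ring of rational functions on which every $\ord_{ab}$ is nonnegative. The inertia group of $\ord_{ab}$ is generated by the transposition $(ab)$. Thus \eqref{cb} says exactly that $\ord_{ab}(Ff)\ge m$ for all $f\in\mathcal{R}$.

Without \eqref{ca}, such modules occur as the homology of affine Springer fibers \cite{Kiv,CM,BL}. The construction below uses the nil-Hecke algebra of Kostant and Kumar \cite{KK} and is modeled on Webster's straight line bases for Coulomb branches \cite{Web}.

\begin{lem}\label{free}
The left $\C[\yy]$-module $\mathcal{M}$ is free.
\end{lem}

\begin{proof}
Let $G=\Z^n\rtimes\Sym_n$, with $g=\xx^\lambda\sigma$ acting on $\mathbb{R}^n$ by $v\mapsto\lambda+\sigma v$. Write operators as $F=\sum_g f_g\,g$ with $f_g\in\C(\yy)$. Choose a generic pair of points $\delta,\delta'$ in the region $1>v_1>\dots>v_n>0$. The \emph{height} of $g$ is the distance from $\delta$ to $g\delta'$. Let $\ell_{ab}(g)$ count the hyperplanes $v_a-v_b=c$, with $c\in\Z$, which separate these two points. Let $G_{ab}$ be the infinite dihedral group generated by the reflections in all the hyperplanes $v_a-v_b=c$. For $g=\xx^\lambda\sigma$ with $\lambda\in\mathbb{N}^n$, put
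\[
D_g=\prod_{a<b}(y_a-y_b)^{\max(0,\,m-\ell_{ab}(g))}\prod_a y_a^{\max(0,\,m_a-\lambda_a)}.
\]
We show that the coefficient of a highest term $g$ of any $F\in\mathcal{M}$ is divisible by $D_g$, and that $\mathcal{M}$ contains an element $F^g=\pm D_g\,g+(\text{terms of smaller height})$. Only finitely many elements lie below any given height, so the $F^g$ then form a basis.

\smallskip\noindent
\emph{Step 1: Divisibility.} The powers of $y_a$ come from \eqref{ca}. Fix $a<b$, and put $\alpha=y_a-y_b$, $u=x_a/x_b$, and $\ell=\ell_{ab}(g)$. By homogeneity, the part of $F$ supported on $G_{ab}g$ satisfies \eqref{cb} for this pair. The coset $G_{ab}g$ has one element for each strip between consecutive hyperplanes, with permutation parts alternating between $\sigma$ and $(ab)\sigma$. Within the coset, larger $\ell_{ab}$ implies larger height, so only $2\ell+1$ strips can contribute.

Write the parts of $F_\sigma$ and $F_{(ab)\sigma}$ in question as $\sum\alpha^iA_i$ and $\sum\alpha^iB_i$, with $A_i,B_i$ free of $y_a$. Up to monomial factors, $A_i$ and $B_i$ are polynomials in $u$ of degrees at most $\ell$ and $\ell-1$. By \eqref{cb}, $(u-1)^{m-1-i}$ divides $B_i$ and $(u-1)^{m-i}$ divides $A_i+B_i$. For $i<m-\ell$ this forces $B_i=0$ and then $A_i=0$.

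\smallskip\noindent
\emph{Step 2: Construction of $F^g$.} Let $G$ act on $\Sigma=\C[\yy,\hbar,\kappa,\eta]$, with $\xx^\lambda$ sending $y_a$ to $y_a-\lambda_a\hbar$. For $a\ne b$ and $c\in\Z$, call $y_a-y_b+c\hbar$ a \emph{root}, and call
\[
y_a-y_b+\kappa+c\hbar,\qquad y_a+\eta+c\hbar
\]
\emph{weights}. A root $\beta$ has a reflection $s_\beta\in G$ and a divided difference $\partial_\beta=\beta^{-1}(1-s_\beta)$. Let $\mathcal{N}$ be the algebra generated by $\Sigma$, $G$, and the $\partial_\beta$.

We evaluate roots and weights at real points $(\yy,\kappa,\eta)$ by setting $\hbar=1$. Let $e(\xi,\xi')$ be the product of the weights which are positive at $\xi$ and negative at $\xi'$. Let $\mathcal{B}(\xi,\xi')$ consist of those $\sum f_hh\in\mathcal{N}$ for which $e(\xi,h\xi')$ divides $f_h$ for every $h$, once the roots have been inverted. A weight positive at $\xi$ and negative at $hh'\xi''$ divides $e(\xi,h\xi')$ or $h(e(\xi',h'\xi''))$. Therefore
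\begin{equation}\label{comp}
\mathcal{B}(\xi,\xi')\,\mathcal{B}(\xi',\xi'')\subseteq\mathcal{B}(\xi,\xi'').
\end{equation}

Take $\xi=(\delta,-m,\eta_0)$ and $\xi'=(\delta',0,0)$, with $\eta_0$ generic subject to $\lfloor\delta_a+\eta_0\rfloor=m_a$. Along the segment from $\xi$ to $g\xi'$, the hyperplanes of roots and weights are crossed one at a time. Record, from left to right, a factor $\partial_\beta$ for each root hyperplane $\beta=0$, and a factor $\psi$ for each weight $\psi$ that turns negative. End with the factor $g$, and call the product $W_g$. Applying \eqref{comp} to points between the crossings gives $W_g\in\mathcal{B}(\xi,\xi')$. Here we use that $s_\beta$ fixes the crossing point, where no weight vanishes.

The coefficient of $g$ in $W_g$ is $e(\xi,g\xi')$ divided by the roots crossed. The segment determines a minimal gallery, so by the subword property every other term $h$ is below $g$ in Bruhat order. Thus $h\delta'$ is reached from $g\delta'$ by successive reflections in hyperplanes separating the current point from $\delta$. Each such reflection lowers height and preserves positivity of all coordinates. In particular, no negative powers of $\xx$ occur.

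Let $F^g$ be $\prod_{a<b}(y_a-y_b)^m$ times the specialization of $W_g$ at $\hbar=\kappa=\eta=0$. The product $e(\xi,g\xi')$ contains $\max(0,\ell_{ab}(g)-m)$ weights of the first kind for the pair $\{a,b\}$, and $\max(0,m_a-\lambda_a)$ of the second kind for the index $a$. Hence $F^g$ has leading coefficient $\pm D_g$. The same count for the other terms gives \eqref{ca}, provided that the coefficients of $F^g$ are polynomials. The specialized generators of $\mathcal{N}$ preserve $\mathcal{R}$, because $\ord_{ab}(f-u^c\,(ab)f)\ge1$ for $f\in\mathcal{R}$. This gives \eqref{cb}.

\smallskip\noindent
\emph{Step 3: The coefficients of $F^g$ have no pole along $\alpha=y_a-y_b$.} Let $\Sigma'$ be the localization of $\Sigma$ at the prime $(\alpha,\hbar,\kappa,\eta)$. Let $\mathcal{N}'$ be generated by $\Sigma'$ and the $\partial_{\alpha+c\hbar}$. The roots of all other pairs are units of $\Sigma'$, so $\sum_{h\in G}\mathcal{N}'h$ is stable under right multiplication by $\mathcal{N}$. Thus the part of $W_g$ supported on a coset $G_{ab}h_0$ lies in $\mathcal{N}'h_0$. We may assume $\ell_{ab}(h_0)=0$.

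The algebra $\mathcal{N}'$ is spanned over $\Sigma'$ by alternating products of the two divided differences for the walls of the strip containing $\delta$. So if $h$ maximizes $\ell_{ab}$ on the support of an element of $\mathcal{N}'h_0$, the denominator of its coefficient divides the product of the $\ell_{ab}(h)$ separating roots.

Now repeat the construction of $W_h$ using only the roots and the weights of the first kind for the pair $\{a,b\}$, and call the result $W'_h$. Roots and weights are distinct primes. By the previous paragraph, we can therefore strip off leading terms and write our part of $W_g$ as a $\Sigma'$-linear combination of the $W'_h$. The coefficients of $W_h'$ are homogeneous functions of $\alpha,\hbar,\kappa$ of degree $-\min(m,\ell_{ab}(h))$. Their specializations thus have poles of order at most $m$, as required.
\end{proof}

We next recall the geometry that we need. Let $S=\C[x,y]$. Let $\Hilb_n$ be the Hilbert scheme of ideals of colength $n$ in $S$, with tautological bundle $B_n$ and ample line bundle $\OO_n(1)=\det B_n$. Let $I_\mu$ be the monomial ideal of $\mu$, and put $U_n=\Hilb_n\times\C^2$. The nested Hilbert scheme $Y_n$ parametrizes pairs $I'\subset I$ of colengths $n+1$ and $n$. With $p=(x,y)$ the support of $I/I'$, it has two maps
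\[
\rho=(I,p)\colon Y_n\to U_n,\qquad\pi=(I',p)\colon Y_n\to U_{n+1},
\]
and a line bundle $L=I/I'=\OO_{n+1}(1)\otimes\OO_n(-1)$. We omit pullbacks of bundles from the notation and write $p_a=(x_a,y_a)$.

\smallskip\noindent
(G1) \cite{H1} The isospectral Hilbert scheme $X_n\subset\Hilb_n\times\C^{2n}$ is the blowup of $\C^{2n}$ along the ideal $J$ of $\bigcup\{p_a=p_b\}$, and $\OO_n(1)$ pulls back to $J\OO_{X_n}$. The pushforward of $\OO_{X_n}$ to $\Hilb_n$ is a vector bundle $P_n$, the \emph{Procesi bundle}. It is a quotient of $\C[\xx,\yy]\otimes\OO$, and its fiber at $I_\mu$ is the quotient $R_\mu$ of $\C[\xx,\yy]$ dual to $M_\mu$. Multiplication followed by projection to the sign component is a perfect pairing $P_n\otimes P_n\to\OO_n(1)$.

\smallskip\noindent
(G2) \cite{Che,ES} The scheme $Y_n$ is smooth and irreducible of dimension $2n+2$. The map $\rho$ is the blowup of the universal subscheme, and $L$ is the ideal of the exceptional divisor. The locus where $I'$ is supported at $n+1-c$ points has codimension $c$.

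\smallskip\noindent
(G3) \cite[Section 3]{H1} The scheme $X'=X_n\times_{\Hilb_n}Y_n$ is reduced and irreducible. Moreover, $R\pi_*P_n=P_{n+1}$, with $p$ acting as $p_{n+1}$.

\smallskip\noindent
(G4) \cite{ES,Neg} Near a point $o$ of the universal subscheme in $U_{n+1}$, the universal ideal has a minimal free resolution $\varphi\colon\GG\to\FF$ with ranks $d$ and $d+1$, where $\binom{d+1}{2}\le n+1$. As schemes over a neighborhood of $o$,
\[
Y_n=\{\text{lines }\ell\subset\GG:\varphi\ell=0\},\qquad
Y_{n+1}=\{\text{lines }\ell\subset\FF^*:\varphi^*\ell=0\}.
\]
The bundle $L$ is $\OO(-1)$ on the first and $\OO(1)$ on the second. We write $Q=\GG/\ell$ and $Q'=\FF^*/\ell$ for the quotient bundles.

\smallskip\noindent
(G5) The bundle $P_n^*$ is a tilting generator with endomorphism ring $\C[\xx,\yy]\rtimes\Sym_n$ \cite{H2}. The bundle $P_n\otimes P_n$ has no higher cohomology, and $\C[\xx,\yy]\otimes\C[\xx,\yy]$ surjects onto its global sections \cite[Sections 3 and 7]{BL}. These facts are needed only for addition families.

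\begin{lem}\label{local}
For $0\le j\le d-1$, the following hold over a neighborhood of $o$.\\
1. Up to determinant factors, $\pi_*\Lambda^jQ$ has the free resolution
\[
0\to\Lambda^{j+1}\GG\xrightarrow{\Lambda^{j+1}\varphi}\Lambda^{j+1}\FF\cong\Lambda^{d-j}\FF^*\xrightarrow{\Lambda^{d-j}\varphi^*}\Lambda^{d-j}\GG^*\cong\Lambda^j\GG.
\]
2. On $Y_{n+1}$, the sheaf $\rho^*\coker(\Lambda^{j+1}\varphi)$ modulo torsion is $\Lambda^{d-j}Q'$.\\
3. On $Y_n$, the bundle $\Lambda^jQ$ is a direct summand of $P_n$.
\end{lem}

\begin{proof}
1. We use the geometric method of \cite{Wey}. By (G2), $Y_n$ has the expected codimension in $\mathbb{P}(\GG)$. So $\Lambda^jQ$ has a Koszul resolution with terms $\Lambda^a\FF^*\otimes\Lambda^jQ(-a)$ for $0\le a\le d+1$. By Bott's formula, cohomology occurs only for $a=0,\ d-j,\ d+1$, in degrees $0,\ d-j-1,\ d-1$. This gives the three terms. The complex is pulled back from the space of all matrices, where it is $GL(\FF)\times GL(\GG)$-equivariant. The Cauchy formula then determines both maps up to scalars, which are nonzero because the complex resolves a torsion module.

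2. The map $\GG\to Q'^*\subset\FF$ is generically an isomorphism. So the torsion-free quotient is $\Lambda^{j+1}\FF/\Lambda^{j+1}Q'^*\cong\Lambda^jQ'^*(1)\cong\Lambda^{d-j}Q'$.

3. Map $\Lambda^jB_n$ to $P_n$ by $f_1\wedge\dots\wedge f_j\mapsto\det(f_a(p_b))_{a,b\le j}$, and map $\Lambda^{n-j}B_n$ similarly using $p_{j+1},\dots,p_n$. The pairing of (G1) restricts to a nonzero multiple of the wedge pairing. Hence $\Lambda^jB_n$ is a summand of $P_n$.

By Part 1, $\pi_*\OO(1)$ is generated by $\GG^*$, so the surjection $B_{n+1}^*\to L^{-1}=\OO(1)$ factors through $\GG^*$. The resulting map $B_{n+1}^*\to\GG^*$ is onto at $o$, since its image has no common zero on $\pi^{-1}(o)=\mathbb{P}^{d-1}$. Thus $B_n=B_{n+1}/L$ is the sum of $Q$ and a free module.
\end{proof}

The exceptional divisor of $\rho$ pulls back to $E_1+\dots+E_n$ on $X'$, where $p=p_a$ on the prime divisor $E_a$. Let $P_n^{(s)}\subseteq P_n$ be the ideal of $E_1\cup\dots\cup E_s$, a reflexive sheaf on $Y_n$. We have $P_n^{(0)}=P_n$ and $P_n^{(n)}=P_n\otimes L$. Comparing in codimension one and relabeling the points, the pairing of (G1) gives
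\begin{equation}\label{dual}
(P_n^{(s)})^*\cong P_n^{(n-s)}\otimes\OO_{n+1}(-1).
\end{equation}
On $Y_n$, the bundle $P_{n+1}$ is the structure sheaf of $Y_n\times_{\Hilb_{n+1}}X_{n+1}$. This scheme is reduced, being flat and generically \'etale over $Y_n$. It has $n+1$ components $\{p=p_a\}$, each isomorphic to $X'$. Let $K_i\subseteq P_{n+1}$ be the ideal of the union of the first $i$ components.

\begin{lem}\label{vanish}
Suppose that $P_r^{(s)}$ is locally free for all $s\le r\le n$. Then for $0\le s\le n$:\\
1. $K_s/K_{s+1}\cong P_n^{(s)}$;\\
2. $R^i\pi_*(P_n\otimes P_n^{(s)})=0$ for $i>0$.
\end{lem}

\begin{proof}
1. Restriction to component $s+1$ embeds $K_s/K_{s+1}$ in $P_n^{(s)}$. Where $I'$ is curvilinear, we may choose coordinates so that $x$ generates the algebra $S/I'$. There $X'$ is smooth, and $\prod_{a\le s}(x-x_a)\in K_s$ generates $P_n^{(s)}$.

The remaining locus has codimension at least three. Indeed, by (G2) we need only consider a triple point with ideal $(x,y)^2$, and this is a proper closed condition on an irreducible stratum of codimension two.

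Now use descending induction on $s$, starting from $K_{n+1}=0$. The sheaf $K_s$ is reflexive, and $K_{s+1}$ is locally free by induction. So their quotient has depth at least two at all points of codimension at least three. The embedding is therefore an isomorphism.

2. We use induction on $n$. For $n\le1$ the map $\pi$ is finite. For $n=2$ its fibers have dimension at most one, so $R^1\pi_*$ is right exact. As $P_2$ is globally generated, it is enough to show that $R^1\pi_*P_2^{(s)}=0$. For $s=0$ this is (G3). For $s=1$, the sheaf is a quotient of $K_1$, and (G3) applied to $0\to K_1\to P_3\to P_2\to0$ gives $R^1\pi_*K_1=0$. For $s=2$, the sheaf is locally the restriction of $\OO(-1)\oplus\OO$ from $\mathbb{P}(\GG)$.

Let $n\ge3$ and $\mathcal{E}=P_n\otimes P_n^{(s)}$. Suppose $I'$ has length $r+1\le n$ at $p$. \'Etale locally on $U_{n+1}$, the scheme $Y_n$ is then $Y_r\times\Hilb_{n-r}$, and $P_n^{(s)}$ is a sum of bundles $P_r^{(s')}\boxtimes P_{n-r}$. By induction, the higher direct images of $\mathcal{E}$ are supported where $I'$ is concentrated at $p$. So they are killed by powers of the functions $z_a=y_a-y$, which we let act on the factor $P_n^{(s)}$.

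For large $m$, put $\Gamma=R\Gamma(Y_n,\mathcal{E}\otimes\OO_{n+1}(m-1))$. Then $H^i(\Gamma)$ is the space of sections of the globally generated sheaf $R^i\pi_*\mathcal{E}\otimes\OO_{n+1}(m-1)$. By (G1),
\[
\mathcal{E}\otimes\OO_{n+1}(m-1)\cong\mathcal{H}om\bigl(P_n,\ P_n^{(s)}\otimes\OO_n(m)\otimes L^{m-1}\bigr).
\]
A rational section of this bundle is an operator $\sum F_\sigma\sigma$, and its regularity can be tested in codimension one. Regularity where $p,p_1,\dots,p_n$ are distinct says that the $F_\sigma$ are polynomials. After translating by $p$, regularity along the two boundary divisors is \eqref{ca} and \eqref{cb}. Thus $H^0(\Gamma)\cong\mathcal{M}\otimes\C[x,y]$, which is free over $\C[z_1,\dots,z_n]$ by Lemma \ref{free}.

We finish with a depth argument like that of \cite{H1}. By (G2), the locus $z_1=\dots=z_n=0$ has codimension $n$ in $X'$. Since $\mathcal{E}$ is a maximal Cohen--Macaulay sheaf on $X'$, the local cohomology of $\Gamma$ along $(z_1,\dots,z_n)$ vanishes in degrees below $n$. The same holds for the free module $H^0(\Gamma)$. The truncation $\tau_{\ge1}\Gamma$ equals its own local cohomology, so it vanishes in degrees below $n-1$. But the fibers of $\pi$ have dimension $d-1\le n-2$. Hence $\tau_{\ge1}\Gamma=0$.
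\end{proof}

We can now split the Procesi bundle. The use of $\bigoplus\Lambda^jQ$ as a tilting bundle on a resolution of a determinantal variety comes from \cite{BLV}.

\begin{thm}\label{split}
Let $n\ge0$, and let $o\in U_{n+1}$ lie on the universal subscheme.\\
1. Over the completed local ring of $o$, the bundle $P_n$ on $Y_n$ is a direct sum of bundles $\Lambda^jQ$.\\
2. The restriction of $P_{n+2}$ to the fiber $\rho^{-1}(o)=\mathbb{P}^d\subset Y_{n+1}$ is a direct sum of bundles $\Lambda^jQ'$.
\end{thm}

\begin{proof}
We show by induction that the hypothesis of Lemma \ref{vanish} always holds, proving both parts along the way. It is trivial for $n=0$. Assume it for $n$, and work over the completed local ring of $o$.

1. Put $\TT=\bigoplus_{j=0}^{d-1}\Lambda^jQ$, so that $\TT^*\cong\TT(-1)$. Lemma \ref{local}(3), Lemma \ref{vanish}(2), and \eqref{dual} give
\begin{equation}\label{ext}
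\Ext^{>0}(P_n^{(s)},\TT)=0,\qquad\Ext^{>0}(\TT(-1),P_n^{(s)})=0.
\end{equation}
In particular $\Ext^{>0}(\TT,\TT)=0$. By Beilinson's theorem $\TT$ generates the derived category of $\mathbb{P}(\GG)$, and hence that of the closed subscheme $Y_n$. So $\TT$ is a tilting bundle.

Let $V_i=P_{n+1}/K_i$. Both $V_i$ and $K_i$ are filtered by the bundles $P_n^{(s)}$. Thus $\Ext^{>0}(V_i,\TT)=0$. In the exact sequence
\[
0\to\Lambda^{j-1}Q(-1)\to\Lambda^j\GG\otimes\OO\to\Lambda^jQ\to0,
\]
the first two terms are sums of summands of $\TT(-1)$, since $\OO\cong\Lambda^{d-1}Q(-1)$. So \eqref{ext} gives $\Ext^{\ge2}(\TT,K_i)=0$. As $P_{n+1}$ is free here, it follows that $\Ext^{>0}(\TT,V_i)=0$.

The tilting equivalence therefore sends $V_i$ to a module of finite projective dimension over $\mathrm{End}(\TT)$ with no higher $\Ext$ into $\mathrm{End}(\TT)$. Such a module is projective. Each $\Lambda^jQ$ is indecomposable on $\mathbb{P}^{d-1}$, so the Krull--Schmidt theorem shows that $V_i$ is a direct sum of bundles $\Lambda^jQ$. Part 1 is the case $V_1\cong P_n$.

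2. The second part of \eqref{ext} gives $R^1\pi_*K_i=0$, and $\pi_*\OO$ is cyclic by Lemma \ref{local}(1). So on $U_{n+1}$ we have an exact sequence
\[
0\to\mathfrak{a}_i\to P_{n+1}\otimes\OO_{U_{n+1}}\to\pi_*V_i\to0,
\]
where $\mathfrak{a}_i$ is the ideal of $\bigcup_{a\le i}\{p=p_a\}$ in $X_{n+1}\times\C^2$. By Lemma \ref{local}(1) and the uniqueness of minimal resolutions, $\mathfrak{a}_i$ is a direct sum of a free module and modules $\coker(\Lambda^{j+1}\varphi)$. By Lemma \ref{local}(2), the image of $\rho^*\mathfrak{a}_i$ in the bundle $P_{n+1}$ on $Y_{n+1}$ is a direct sum of exterior powers of $Q'$.

This image agrees with the reflexive sheaf $P_{n+1}^{(i)}$ in codimension one, so the two are equal. Away from the exceptional divisor $P_{n+1}^{(i)}=P_{n+1}$. Thus $P_{n+1}^{(i)}$ is locally free, which completes the induction. By Lemma \ref{vanish}(1), the restriction of $P_{n+2}$ to $\mathbb{P}^d$ is now filtered by exterior powers of $Q'$. These form a strong exceptional collection, so the filtration splits.
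\end{proof}

Theorem \ref{split} determines the relative position of the modules in a family.

\begin{thm}\label{main}
Let $\nu^1,\dots,\nu^k\vdash n$ be a removal family or an addition family. There are bigraded $\Sym_n$-submodules $M^A\subset\C[\xx,\yy]$, indexed by the nonempty subsets $A\subseteq[k]$, such that
\[
\sum_i M_{\nu^i}=\bigoplus_AM^A,\qquad M_{\nu^i}=\bigoplus_{A\ni i}M^A,\qquad
\Frob(M^A)=\frac{(-\nabla)^{k-|A|}\,\mathrm{I}(q,t)}{\prod_{l\notin A}T_l}.
\]
In particular, the $M_{\nu^i}$ generate a distributive lattice, their intersection has Frobenius character $\mathrm{I}(q,t)$, and $(-\nabla)^j\mathrm{I}(q,t)$ is Schur positive for $0\le j<k$.
\end{thm}

\begin{proof}
We may assume $k\ge2$. Let $\mu$ be the common partition of $n\pm1$ and let $o=(I_\mu,0)$. The ideals $I_{\nu^i}$ are coordinate points of the projective space $\pi^{-1}(o)$ or $\rho^{-1}(o)$. Let $Z=\mathbb{P}(W)$ be their span. The torus $(\C^*)^2$ acts on $Z$, and $\OO_n(1)$ has degree one on $Z$. So we may give $W$ a basis $w_1,\dots,w_k$ of weights $T_1^{-1},\dots,T_k^{-1}$.

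The quotient bundle of a projective space restricts on a linear subspace to the sum of the quotient bundle and a trivial bundle. Writing $Q$ for the quotient bundle of $Z$, Theorem \ref{split} gives
\begin{equation}\label{PZ}
P_n|_Z\cong\bigoplus_{j=0}^{k-1}\Phi_j\otimes\Lambda^jQ.
\end{equation}
Here $\Phi_j$ is canonically the quotient of $\Hom(\Lambda^jQ,P_n|_Z)$ by the maps which factor through sums of higher exterior powers. Splitting these quotient maps equivariantly makes \eqref{PZ} equivariant for the reductive group $\Sym_n\times(\C^*)^2$.

We claim that $\C[\xx,\yy]$ surjects onto $H^0(Z,P_n)=\bigoplus\Phi_j\otimes\Lambda^jW$. For a removal family, Theorem \ref{split}(1) and Lemma \ref{local}(1) show that this space is a quotient of the fiber of $\pi_*P_n$ at $o$. By (G3), that fiber is $R_\mu/(x_{n+1},y_{n+1})$, which proves the claim.

For an addition family, (G5) gives a finite left resolution of $P_n$ by summands of sums of copies of $P_n^*$. By \eqref{PZ}, $P_n^*|_Z$ has no higher cohomology. So $H^0(Z,P_n)$ is spanned by the images of $H^0(Z,P_n^*)$ under global maps $P_n^*\to P_n$. By (G5), such a map is a sum of compositions $P_n^*\to\OO\to P_n$ given by polynomials. Since $H^0(Z,\OO)=\C$, the claim follows.

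For $A\neq\emptyset$, let $R^A=\Phi_{k-|A|}\otimes\bigwedge_{l\notin A}w_l$. Then $H^0(Z,P_n)=\bigoplus R^A$. Evaluation at $I_{\nu^i}$ is a surjection onto $R_{\nu^i}$ with kernel $\bigoplus_{A\not\ni i}R^A$. Taking graded duals yields the modules $M^A$.

Finally, put $\phi_j=\Frob(\Phi_j)$. The fibers of \eqref{PZ} give
\begin{equation}\label{system}
\Ht_{\nu^i}=\sum_j\phi_j\,e_j(T_l^{-1}:l\ne i).
\end{equation}
The $T_l$ are distinct, so this system has a unique solution. By \eqref{Idef} we have $\prod_{l\ne i}(1-\nabla/T_l)\,\mathrm{I}(q,t)=\Ht_{\nu^i}$, and hence $\phi_j=(-\nabla)^j\mathrm{I}(q,t)$.
\end{proof}

Part 1 of Theorem \ref{split} holds in a neighborhood of the fiber, and so it also describes $R_\mu$ as a module over a single pair of variables. This is what Conjecture \ref{hole} requires.

\begin{thm}\label{holethm}
Let $D$ be obtained from $\mu\vdash n+1$ by deleting a cell $(a,b)$ with shadow $\tau$. Then $M_D$ is a sum of $|\tau|$ regular representations, and $\Frob(M_D)=\sum_\sigma c_{\tau\sigma}\Ht_{\mu-\tau+\sigma}$.
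\end{thm}

\begin{proof}
Let $S$ act on $R_\mu$ through $p_{n+1}$. The determinant $\Delta_\mu$ is translation invariant, so setting $p_{n+1}=0$ is injective on $M_\mu$. This substitution sends $\partial_{x_{n+1}}^a\partial_{y_{n+1}}^b\Delta_\mu$ to a nonzero multiple of $\Delta_D$, and the span of its derivatives onto $M_D$. By duality,
\begin{equation}\label{MD}
\Frob(M_D)=q^{-a}t^{-b}\Frob(x^ay^bR_\mu).
\end{equation}

Let $(a_i,b_i)$ be the corners of $\mu$, with $a_1<\dots<a_d$, and let $\nu^1,\dots,\nu^d$ be the corresponding removal family. The transpose $\varphi_\mu^*$ of the minimal resolution of $I_\mu$ has columns
\[
x^{a_1+1}\epsilon_1,\qquad y^{b_i-b_{i+1}}\epsilon_i-x^{a_{i+1}-a_i}\epsilon_{i+1}\quad(1\le i<d),\qquad y^{b_d+1}\epsilon_d.
\]
Let $N_j(\mu)=\coker(\Lambda^{d-j}\varphi_\mu^*)$ for $0\le j<d$, and let $N_j(\mu)=0$ otherwise. Grade this $S$-module so that its generating space is $\Lambda^jW$.

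Choose $\varphi$ equivariantly on a torus-stable affine neighborhood of $o=(I_\mu,0)$. By Theorem \ref{split}(1), the maps $\Lambda^jQ\to P_n$ defined over this neighborhood surject onto $\Phi_j$. An equivariant splitting extends \eqref{PZ} to an equivariant map, which is an isomorphism over a neighborhood of $o$ because $\pi$ is proper. Push it forward and restrict to $\{I_\mu\}\times\C^2$. By (G3) and Lemma \ref{local}(1),
\begin{equation}\label{Rmu}
R_\mu\cong\bigoplus_j\Phi_j\otimes N_j(\mu)
\end{equation}
as bigraded $S[\Sym_n]$-modules. The sheaf $\pi_*\Lambda^jQ$ is maximal Cohen--Macaulay of rank $\binom{d-1}{j}$ on the universal subscheme, hence flat over $\Hilb_{n+1}$. So $\dim N_j(\mu)=\binom{d-1}{j}|\mu|$.

We next compute $xN_j(\mu)$. Let $\mu^-$ be the shadow of $(1,0)$, possibly empty. Define $N'_j$ like $N_j(\mu)$, but with the first column of $\varphi_\mu^*$ divided by $x$. Multiplication by $x$ induces a surjection $N'_j\to xN_j(\mu)$. If $a_1>0$, then $N_j'=N_j(\mu^-)$. If $a_1=0$, the new matrix is equivalent to $(1)\oplus\varphi^*_{\mu^-}$, and
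\[
N'_j\cong N_j(\mu^-)\oplus\bigl(w_1\otimes N_{j-1}(\mu^-)\bigr).
\]
In both cases the surviving corners keep their weights $T_l^{-1}$, and $\dim N'_j=\binom{d-1}{j}|\mu^-|$.

Modulo $x$, the matrix $\varphi_\mu^*$ is diagonal apart from a zero column. Its entries are powers of $y$ whose exponents sum to $b_1+1=|\mu|-|\mu^-|$. Hence $N_j(\mu)/xN_j(\mu)$ has dimension $\binom{d-1}{j}(|\mu|-|\mu^-|)$, and our surjection is an isomorphism.

The same argument applies to $y$. Let $A\subseteq[d]$ index the corners in the shadow of $(a,b)$, and let $W'$ be the span of the $w_l$ with $l\notin A$. Iterating, we obtain
\begin{equation}\label{shadow}
x^ay^bN_j(\mu)\cong\bigoplus_{r}\Lambda^{j-r}W'\otimes N_r(\tau)
\end{equation}
with a degree shift of $(a,b)$, where the corners of $\tau$ carry the weights $T_l^{-1}$ for $l\in A$. This space has dimension $\binom{d-1}{j}|\tau|$. Comparing \eqref{Rmu} with a fiber of \eqref{PZ} proves the first assertion.

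The $\Ht_{\nu^i}$ are linearly independent over $\mathbb{Q}(q,t)$, so by \eqref{system} the $\phi_j$ are as well. Comparing their coefficients in \eqref{Rmu} and in the Pieri rule gives the Hilbert series
\[
\ch N_j(\mu)=\sum_i c_{\mu\nu^i}\,e_j(T_l^{-1}:l\ne i).
\]
This identity persists when all corner weights are multiplied by one monomial, so it applies to $\tau$ with the weights in \eqref{shadow}. Let $\sigma^i$ be $\tau$ with corner $i$ removed. We get
\[
q^{-a}t^{-b}\ch\bigl(x^ay^bN_j(\mu)\bigr)=\sum_{i\in A}c_{\t\sigma^i}\,e_j(T_l^{-1}:l\in[d],\ l\ne i).
\]
Multiply by $\phi_j$, sum over $j$, and use \eqref{system} and \eqref{MD}.
\end{proof}

Forgetting the grading brings us back to Catalan objects. Below, $\rr$ ranges over types with $r_1=0$. We put $e^{\rr}=\prod e_i^{r_i}$ and $K(\mathbf{0})=1$. The evaluation of $\mathrm{I}(1,1)$ behind Part 1 is due to Kim, Lee, and Oh \cite{KLO}. Part 1 completes the proof of Conjecture \ref{SF}.

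\begin{thm}\label{ungraded}
Let $M=M_{\nu^1}\cap\dots\cap M_{\nu^k}$, regarded as an ungraded $\Sym_n$-module.\\
1. For a removal family,
\[
\Frob(M)=\sum_{\|\rr\|-|\rr|=k-1}(-1)^{\|\rr\|}K(\rr)\,h_1^{n-\|\rr\|}h^{\rr},\qquad\dim M=\frac{n!}{k}.
\]
2. For an addition family,
\begin{gather*}
\Frob(M)=e_1^n-\sum_{1\le\|\rr\|-|\rr|\le k-1}(-1)^{\|\rr\|}C(\rr)\,e_1^{n-\|\rr\|}e^{\rr},\\
\dim M=n!\int_0^1\binom{\theta+k-2}{k-1}\,d\theta.
\end{gather*}
3. For an addition family with $k\ge2$ and any $A$ of size $k-1$, the $\Sym_{n-k+1}$-invariants of $M^A$ form the permutation module of $\Sym_{k-1}$ on parking functions with no returns.
\end{thm}

The first values of the integral are $1,\frac12,\frac5{12},\frac38,\frac{251}{720}$. For instance, the intersection $M_{(3,1)}\cap M_{(2,2)}\cap M_{(2,1,1)}$ has dimension $10$ and bigraded character $s_4+(q+t)s_{31}+qt\,s_{211}$.

\section{Proof of Theorem \ref{ungraded} using Lagrange Inversion}

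By Theorem \ref{main} we must evaluate $\mathrm{I}(1,1)$. We first set $t=1$. The standard specialization of the Macdonald polynomials is
\[
\Ht_\mu(X;q,1)=\prod_iH_{\mu_i},\qquad H_a=(q;q)_a\,h_a[X/(1-q)].
\]
Let $H(\psi)=\sum h_r\psi^r$ and $E(\psi)=\sum e_r\psi^r$. Multiplying the series $\sum_ah_a[X/(1-q)]\psi^a$ by $E(-\psi)$ replaces $\psi$ by $q\psi$. Therefore
\begin{equation}\label{rec}
H_a=\sum_{r=1}^a(-1)^{r-1}e_r\,H_{a-r}\prod_{i=1}^{r-1}(1-q^{a-i}).
\end{equation}
Invert $e_1=h_1$. By successive approximation, there is a unique power series $\Psi(q,z)$ in $1-q$ and $1-z$ such that
\begin{equation}\label{Psi}
1=\sum_{r\ge1}(-1)^{r-1}e_r\prod_{i=1}^{r-1}(1-zq^{-i})\prod_{i=0}^{r-1}\Psi(q,zq^{-i}).
\end{equation}
At $z=q^a$ the terms with $r>a$ vanish. So \eqref{rec} and induction give $\Psi(q,q^a)=H_{a-1}/H_a$. At $q=1$, put $\psi=(1-z)\Psi(1,z)$. Then \eqref{Psi} reads
\begin{equation}\label{inv}
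z=E(-\psi)=1/H(\psi).
\end{equation}

Write $\langle-\rangle$ for coefficient extraction. Let $f(q,w)$ be a power series in $1-q$ and $1-w$, and let $w_1,\dots,w_k$ be distinct powers of $q$. Since divided differences tend to Taylor coefficients,
\begin{equation}\label{limit}
\lim_{q\to1}\sum_if(q,w_i)\prod_{l\ne i}\frac{w_l}{w_l-w_i}=\langle(1-w)^{k-1}\rangle\frac{f(1,w)}{w}.
\end{equation}

\smallskip\noindent
\emph{Part 1.} Suppose $\nu^i$ is obtained from $\mu$ by shortening a row of length $a_i$. The $a_i$ are distinct. At $t=1$ we have $\Ht_{\nu^i}=\Ht_\mu\Psi(q,q^{a_i})$, and $T_i$ is proportional to $q^{-a_i}$. Apply \eqref{limit} with $w=1/z$, and put $s=w-1=h_1\psi+h_2\psi^2+\cdots$. Lagrange inversion gives
\[
\mathrm{I}(1,1)=(-1)^{k-1}h_1^{n+1}\langle s^k\rangle\psi
=\frac{(-1)^{k-1}h_1^{n+1}}{k}\langle\psi^{k-1}\rangle(h_1+h_2\psi+\cdots)^{-k}.
\]
The coefficient of $h_1^{n-\|\rr\|}h^\rr$ is $(-1)^{\|\rr\|}(k+|\rr|-1)!/(k!\,\rr!)=(-1)^{\|\rr\|}K(\rr)$. To find the dimension, substitute $h_r=1/r!$ and multiply by $n!$. Then $\psi=\log(1+s)$, and the result is $n!/k$.

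\smallskip\noindent
\emph{Part 2.} Suppose $\nu^i$ is obtained from $\mu$ by extending a row to length $a_i$. Now $\Ht_{\nu^i}=\Ht_\mu/\Psi(q,q^{a_i})$, and $T_i$ is proportional to $q^{a_i}$. Apply \eqref{limit} with $w=z$, and put $u=1-z=e_1\psi-e_2\psi^2+\cdots$. We obtain
\begin{equation}\label{add}
\mathrm{I}(1,1)=e_1^{n-1}\langle u^{k-1}\rangle\frac{u}{(1-u)\psi}=e_1^{n-1}\sum_{j=0}^{k-1}\langle u^j\rangle\frac u\psi.
\end{equation}
The terms with $j=0$ and $j=1$ contribute $e_1^n$ and $-e_1^{n-2}e_2$. For $j\ge2$, Lagrange inversion gives
\begin{align*}
\langle u^j\rangle\frac u\psi&=-\frac1{j-1}\langle\psi^j\rangle(e_1-e_2\psi+\cdots)^{1-j}\\
&=-\sum_{\|\rr\|-|\rr|=j}(-1)^{\|\rr\|}\frac{(j+|\rr|-2)!}{(j-1)!\,\rr!}\,e_1^{1-\|\rr\|}e^\rr,
\end{align*}
and the last fraction is $C(\rr)$. Under the substitution $e_r=1/r!$ we have $\psi=-\log(1-u)$. The dimension formula follows from
\[
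\frac{-u}{(1-u)\log(1-u)}=\int_0^1(1-u)^{-\theta}\,d\theta.
\]

\smallskip\noindent
\emph{Part 3.} The module $M^A$ is a complement to the full intersection inside the intersection indexed by $A$. By \eqref{add}, its character is $-e_1^{n-1}\langle u^{k-1}\rangle(u/\psi)$. To take $\Sym_{n-k+1}$-invariants, adjoin a variable $\theta$ to the alphabet and extract the coefficient of $\theta^{n-k+1}$.

Equation \eqref{inv} becomes $\theta\psi=1-(1-u)H(\psi)$. Put $u=\theta v$ and let $\theta\to\infty$. Then $\psi$ tends coefficientwise to the solution of $\psi=vH(\psi)$. This solution is $vP(v)$, where $P=H(vP)$ is the generating function for noncrossing partitions weighted by $h^\rr v^{\|\rr\|}$. The coefficient that we want is therefore
\[
\langle v^{k-1}\rangle\left(1-\frac1{P(v)}\right).
\]
As in Krattenthaler's argument in \cite[Section 3]{Rho}, the series $1-1/P$ counts connected noncrossing partitions by type. Its coefficients are the Frobenius characters of parking functions with no returns. \qed

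\begin{thebibliography}{99}

\bibitem{Arm} {\sc S.~Armon}. A proof of the $n!/2$ conjecture for hook shapes. {\em Ann. Comb.}, {\bf 27} (2023).

\bibitem{BBGHT} {\sc F.~Bergeron, N.~Bergeron, A.~Garsia, M.~Haiman, and G.~Tesler}. Lattice diagram polynomials and extended Pieri rules. {\em Adv. Math.}, {\bf 142} (1999) pp. 244--334.

\bibitem{BG} {\sc F.~Bergeron and A.~Garsia}. Science fiction and Macdonald's polynomials. {\em CRM Proc. Lecture Notes}, {\bf 22} (1999) pp. 1--52.

\bibitem{BL} {\sc P.~Boixeda Alvarez and I.~Losev}. Affine Springer fibers, Procesi bundles, and Cherednik algebras. arXiv:2104.09543.

\bibitem{BLV} {\sc R.-O.~Buchweitz, G.~Leuschke, and M.~Van den Bergh}. Non-commutative desingularization of determinantal varieties I. {\em Invent. Math.}, {\bf 182} (2010) pp. 47--115.

\bibitem{CM} {\sc E.~Carlsson and A.~Mellit}. A combinatorial formula for the nabla operator. Preprint, 2020.

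\bibitem{Che} {\sc J.~Cheah}. Cellular decompositions for nested Hilbert schemes of points. {\em Pacific J. Math.}, {\bf 183} (1998) pp. 39--90.

\bibitem{ES} {\sc G.~Ellingsrud and S.~A.~Str{\o}mme}. An intersection number for the punctual Hilbert scheme of a surface. {\em Trans. Amer. Math. Soc.}, {\bf 350} (1998) pp. 2547--2552.

\bibitem{H1} {\sc M.~Haiman}. Hilbert schemes, polygraphs and the Macdonald positivity conjecture. {\em J. Amer. Math. Soc.}, {\bf 14} (2001) pp. 941--1006.

\bibitem{H2} {\sc M.~Haiman}. Vanishing theorems and character formulas for the Hilbert scheme of points in the plane. {\em Invent. Math.}, {\bf 149} (2002) pp. 371--407.

\bibitem{KLO} {\sc D.~Kim, S.~J.~Lee, and J.~Oh}. Shuffle formula in science fiction for Macdonald polynomials. Preprint, 2023.

\bibitem{Kiv} {\sc O.~Kivinen}. Unramified affine Springer fibers and isospectral Hilbert schemes. {\em Selecta Math.}, {\bf 26} (2020).

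\bibitem{KK} {\sc B.~Kostant and S.~Kumar}. The nil Hecke ring and cohomology of $G/P$ for a Kac--Moody group $G$. {\em Adv. Math.}, {\bf 62} (1986) pp. 187--237.

\bibitem{Kre} {\sc G.~Kreweras}. Sur les partitions non crois\'ees d'un cycle. {\em Discrete Math.}, {\bf 1} (1972) pp. 333--350.

\bibitem{Neg} {\sc A.~Negu\c{t}}. Shuffle algebras associated to surfaces. {\em Selecta Math.}, {\bf 25} (2019).

\bibitem{Rho} {\sc B.~Rhoades}. Enumeration of connected Catalan objects by type. Preprint, 2010.

\bibitem{Sta} {\sc R.~Stanley}. Parking functions and noncrossing partitions. {\em Electron. J. Combin.}, {\bf 4}, 2 (1997).

\bibitem{Web} {\sc B.~Webster}. Koszul duality between Higgs and Coulomb categories $\mathcal{O}$. Preprint, 2016.

\bibitem{Wey} {\sc J.~Weyman}. {\em Cohomology of Vector Bundles and Syzygies}. Cambridge University Press, Cambridge (2003).

\end{thebibliography}
\end{document}
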